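\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\numberwithin{equation}{section}

\newcommand\al{\alpha}
\newcommand\ga{\gamma}
\newcommand\Ga{\Gamma}
\newcommand\la{\lambda}
\newcommand\eps{\varepsilon}
\newcommand\ri{\mathrm{i}}
\newcommand\bC{{\mathbb C}}
\newcommand\bR{{\mathbb R}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Singular spectrum of maximal dimension]{Embedded singular
continuous spectrum of maximal dimension for Schr\"odinger operators
with decaying potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 34L40, Secondary 34A55, 34L05, 28A78}
\keywords{Inverse spectral problems, Schr\"odinger operators, decaying
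potentials, singular continuous spectrum, Hausdorff dimension}

\begin{abstract}
For every $\al\in[\frac12,1)$ we construct a smooth potential
$q(x)=o(x^{-\al})$ on the half-line whose singular continuous spectrum
fills $[0,\infty)$ and has exact Hausdorff dimension $2(1-\al)$. Thus
Remling's upper bound for the dimension is attained by a spectral
measure. We prove the same for the bounds of Christ and Kiselev in all
weighted $L_p$ spaces. The potentials are recovered from prescribed
spectral measures.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intr}

Let $q$ be a real-valued potential on $(0,\infty)$ that decays at
infinity, and let $H(q)$ be the operator $-\frac{d^2}{dx^2}+q$ in
$L_2(0,\infty)$ with the Dirichlet condition at $x=0$. We write $\tau$
for its spectral measure, normalized so that $q=0$ corresponds to
$d\tau_0(E)=\pi^{-1}\sqrt E\,dE$, $E>0$. If $q(x)=O(x^{-\al})$ with
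$\al>\frac12$, then the absolutely continuous spectrum of $H(q)$ is
$[0,\infty)$; see~\cite{DK}. A singular part may be embedded in it, but
the faster $q$ decays, the thinner that part must be. For $1<p\le\infty$
and $1/p+1/p'=1$ we put
\[
    d(p,\ga):=\max\{p',2\}\,\Bigl(\frac1{p'}-\ga\Bigr).
\]

\begin{theoremA}
Assume that $(1+x)^\ga q\in L_p(0,\infty)$ and $0<d(p,\ga)<1$. Then the
singular part of $\tau$ is carried by a set of Hausdorff dimension at
most $d(p,\ga)$.
\end{theoremA}

The case $p=\infty$ is due to Remling~\cite{R1}; it gives the bound
$2(1-\al)$ for $q(x)=O(x^{-\al})$. The case $p\le2$, with the bound
$1-\ga p'$, is due to Christ and Kiselev~\cite{CK}. The remaining cases
follow from $p=2$ by H\"older's inequality.

These proofs estimate the set of energies at which the WKB asymptotics
fail. Remling~\cite{R2} and Kriecherbauer and Remling~\cite{KR} showed
that this set can have dimension $2(1-\al)$. It does not follow that the
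set carries any spectral mass for a fixed boundary condition. Indeed, the
mere existence of singular continuous spectrum for $\al>\frac12$ was one
of Simon's problems~\cite{Si}. It was solved by Kiselev~\cite{Ki}, whose
potentials obey $|q(x)|\le h(x)/(1+x)$ with any given $h(x)\to\infty$;
for slowly growing $h$ their singular spectrum is zero-dimensional by
Theorem~A. Denisov~\cite{Den} had obtained singular continuous spectrum
with $q\in L_2$ by inverse spectral methods, and the spectral measures of
all such potentials were later described in~\cite{KS}. The result closest
to ours is that of Denisov and Kupin~\cite{DKu}, who proved that the
bound of Theorem~A cannot be lowered when $p=2$. Their estimates of $q$
are integral ones and give no pointwise decay of the corresponding order.
We refer to~\cite{DKi} for a survey.

To our knowledge, it has remained open whether a spectral measure can
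attain Remling's bound, or the bound of Christ and Kiselev with $p<2$. We
answer both questions. A non-zero measure is said to have \emph{exact
dimension} $d$ if it is carried by a set of Hausdorff dimension $d$ and
vanishes on all Borel sets of smaller dimension. We shall construct
potentials with the following property:
\begin{itemize}
\item[(S$_d$)] $\tau=\tau_0+\tau_{\mathrm s}$, where $\tau_{\mathrm s}$
is singular continuous, has exact dimension $d$, and
$\supp\tau_{\mathrm s}=[0,\infty)$.
\end{itemize}
For such a potential $H(q)$ has no eigenvalues, and its absolutely
continuous and singular continuous spectra both equal $[0,\infty)$.

\begin{theorem}\label{thm:main1}
For every $\al\in[\frac12,1)$ there is a real $q\in C^\infty[0,\infty)$
that has property {\rm(S$_d$)} with $d=2(1-\al)$ and satisfies, for some
$c>0$,
\[
    |q^{(j)}(x)|\le C_j\,x^{-\al}\exp\bigl(-c(\log x)^{7/8}\bigr),
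    \qquad x\ge1,\quad j=0,1,2,\dots
\]
\end{theorem}

\begin{theorem}\label{thm:main2}
For every $d\in(0,1]$ there is a bounded real $q\in C^\infty[0,\infty)$
that has property {\rm(S$_d$)} and satisfies
\[
    (1+x)^{(1-d)/p'}q^{(j)}\in L_p(0,\infty)
    \qquad\text{for all }1<p<\infty\text{ and }j\ge0.
\]
\end{theorem}

In particular, a potential that lies in every $L_p$ with $p>1$ can have
singular continuous spectrum of full dimension. Applying
Theorem~\ref{thm:main2} when $p\le2$, and Theorem~\ref{thm:main1} with
$\al=\ga+1/p$ when $p>2$, we obtain the following statement.

\begin{corollary}
For all $p$ and $\ga$ admitted in Theorem~A, the bound $d(p,\ga)$ is
attained by a potential with property {\rm(S$_{d(p,\ga)}$)}.
\end{corollary}

Our approach has a parallel in the work of Hryniv and Mykytyuk~\cite{HM} on the
inverse problem in the Sobolev scale. They recover the potential from the
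Gelfand--Levitan--Marchenko (GLM) equation and compare its primitive with
a Fourier series built from the spectral data. The nonlinear remainder is
controlled in a Banach algebra and is better than the linear term, so
that a rough initial estimate can be bootstrapped. Our estimates concern
decay instead of smoothness. One global linearization is useless here:
the Fourier transform of a measure carried by a set of dimension $d$
cannot decay at a power rate faster than $x^{-d/2}$, whereas we need
$x^{-1+d/2}$. We therefore take a Cantor measure and split off the linear
term once at each of its scales. This term is an exponential sum, and the
remainder is estimated in a Wiener algebra.

The outcome is a majorant for the potential. Fix $d\in(0,1]$, put
$\rho_0:=1$ and, for $l\ge1$,
\[
    N_l:=2^l,\qquad
    M_l:=\frac{\rho_{l-1}}{\rho_l}:=16\cdot2^{\,l/d+l^{3/4}},\qquad
    h_l:=\frac{\rho_{l-1}}{2N_l}\ge8\rho_l .
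\]
Given any numbers $\xi_{l,j}\in[-\frac14,\frac14]$, define
\begin{align*}
    A_l&:=\bigl\{\pm(j-\tfrac12+\xi_{l,j})h_l \mid 1\le j\le N_l/2\bigr\},\\
    P_l(x)&:=\max_\Delta\Bigl|\sum_{a\in A_l\cap\Delta}e^{2\ri ax}\Bigr|,
\end{align*}
where $\Delta$ runs over all intervals; thus $1\le P_l\le N_l$. Finally,
let $I_n:=[\rho_{n-1}^{-1},\rho_n^{-1})$ and
$L(n):=n-1-\lceil5n^{1/4}\rceil$, and set $w:=1$ on $[0,1)$ and
\begin{equation}\label{eq:w}
    w(x):=e^{n^{3/2}}\rho_n\prod_{1\le l\le L(n)}P_l(x),\qquad x\in I_n .
\end{equation}

\begin{theorem}\label{thm:major}
For every choice of the $\xi_{l,j}$ there is a real
$q\in C^\infty[0,\infty)$ with property {\rm(S$_d$)} such that
$|q^{(j)}|\le C_jw$ on $[0,\infty)$ for all $j\ge0$.
\end{theorem}

Random $\xi_{l,j}$, in the manner of Salem~\cite{Sa}, lead to
Theorem~\ref{thm:main1}, and $\xi_{l,j}=0$ leads to
Theorem~\ref{thm:main2}.

Section~\ref{sec:pre} expresses the potential through a $2\times2$ matrix
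function $Y$. The behaviour of $Y$ for large $x$ is studied in
Section~\ref{sec:asym}, and the three theorems are proved in
Section~\ref{sec:inverse}. Appendix~\ref{sec:app} contains the facts
about Wiener algebras and exponential sums that we use. The letters $C$
and $c$ denote positive constants, which may depend on $d$.

\section{Preliminaries}\label{sec:pre}

Let $\nu$ be an even positive measure on $\bR$ with all moments finite.
Put $F(x,y):=2\int\sin\la x\,\sin\la y\,d\nu(\la)$ and consider the GLM
equation
\begin{equation}\label{eq:GLM}
    k(x,y)+F(x,y)+\int_0^xk(x,t)F(t,y)\,dt=0,\qquad0\le y\le x .
\end{equation}
The kernel $F$ is smooth and non-negative definite, so the classical
theorem of Gelfand and Levitan~\cite{GL}, \cite[Ch.~2]{Le} takes the
following form.

\begin{proposition}\label{pro:GL}
Equation~\eqref{eq:GLM} has a unique solution $k$, and the potential
$q_\nu(x):=2\frac d{dx}k(x,x)$ is real and smooth. The function
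\[
    u(\la,x):=\sin\la x+\int_0^xk(x,t)\sin\la t\,dt
\]
solves $-u''+q_\nu u=\la^2u$. If $q_\nu$ is bounded, then the spectral
measure of $H(q_\nu)$ is the sum of $\tau_0$ and the image of
$2\la^2d\nu(\la)$ under the map $\la\mapsto\la^2$.
\end{proposition}

The substitution $y=xs$ turns~\eqref{eq:GLM} into an equation on $(0,1)$
whose operator is $\ge I$ and depends smoothly on $x$. Differentiating it
in $x$, we see that $q_\nu$ depends continuously on $F$ in the topology of
locally uniform convergence of all derivatives.

We now rewrite~\eqref{eq:GLM} using the formalism of integrable
operators~\cite{IIKS,De}. Let $\nu$ be a finite positive measure with
compact support, not necessarily even, and let $x\ge0$. Define
$T\colon L_2(-x,x)\to L_2(\nu)$ by
\[
    (Tg)(\la):=\int_{-x}^xg(t)e^{\ri\la t}\,dt .
\]
The operator $K:=TT^*$ has the kernel
$K(\la,\mu)=2\sin[(\la-\mu)x]/(\la-\mu)$, and $B:=I+K\ge I$. Put
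$e_1(\la):=e^{\ri\la x}$, $e_2(\la):=e^{-\ri\la x}$ and $f_j:=B^{-1}e_j$.
The equality $f_j=e_j-Kf_j$ extends $f_j$ to an entire function. We write
$\mathbf e:=(e_1,e_2)^{\mathsf T}$ and
$\mathbf f:=(f_1,f_2)^{\mathsf T}$, denote by $\mathbf e^\sharp$ the row
$(e_2,e_1)$, and put $J:=\operatorname{diag}(1,-1)$. For
$z\notin\supp\nu$ let
\[
    Y_\nu(z):=I+\ri\int\frac{\mathbf f(\mu)\mathbf e^\sharp(\mu)J}{z-\mu}
    \,d\nu(\mu).
\]
Near infinity we have $Y_\nu(z)=I+\sum_{k\ge1}Y_kz^{-k}$, where
\begin{equation}\label{eq:Yk}
    (Y_k)_{jj'}=\ri(-1)^{j'-1}\langle B^{-1}e_j,\Lambda^{k-1}e_{j'}\rangle
\end{equation}
and $\Lambda$ is the multiplication by $\la$ in $L_2(\nu)$. The dependence
on $x$, which is smooth, is suppressed in the notation.

\begin{lemma}\label{lem:Y}
The function $Y_\nu$ has determinant $1$ and the following properties.
\begin{enumerate}
\item If $\nu=\nu'+\nu''$ with positive $\nu'$ and $\nu''$, then
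$Y_\nu Y_{\nu'}^{-1}$ extends analytically to $\bC\setminus\supp\nu''$.
\item The translate of $\nu$ by $a\in\bR$ corresponds to the function
$e^{\ri axJ}Y_\nu(z-a)e^{-\ri axJ}$.
\item With $r:=-2\langle B^{-1}e_1,e_2\rangle$ we have
\[
    \partial_xY_\nu=\ri z[J,Y_\nu]+QY_\nu,\qquad
    Q:=\ri[Y_1,J]=\begin{pmatrix}0&r\\ \bar r&0\end{pmatrix}.
\]
\item If $\nu$ is even, then $r$ is real and $q_\nu=r^2-r'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\mathbf e^\sharp(\mu)J\mathbf e(z)=\ri(z-\mu)K(z,\mu)$, we have
$Y_\nu\mathbf e=\mathbf f$, and the matrix $\mathbf e\,\mathbf e^\sharp J$
is nilpotent. Put
\[
    E_\nu(z):=I+\ri\,\mathbf e(z)\mathbf e^\sharp(z)J\int\frac{d\nu(\mu)}{z-\mu}.
\]
Then $\det E_\nu=1$ and $E_{\nu'+\nu''}=E_{\nu''}E_{\nu'}$. The function
\[
    \Phi_\nu(z):=Y_\nu(z)E_\nu(z)^{-1}
    =I+\ri\int\frac{\mathbf f(\mu)\mathbf e^\sharp(\mu)
        -\mathbf f(z)\mathbf e^\sharp(z)}{z-\mu}\,J\,d\nu(\mu)
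\]
is entire. Hence $\det Y_\nu=\det\Phi_\nu$ is entire and tends to $1$ at
infinity, so it equals $1$. Part~(1) follows from the equality
$Y_\nu Y_{\nu'}^{-1}=\Phi_\nu E_{\nu''}\Phi_{\nu'}^{-1}$. Part~(2) holds
because $K(\la,\mu)$ depends only on $\la-\mu$ and
$\mathbf e(\la+a)=e^{\ri axJ}\mathbf e(\la)$.

The matrix $e^{-\ri zxJ}E_\nu(z)e^{\ri zxJ}$ does not depend on $x$.
Therefore, for $\Psi:=Y_\nu e^{\ri zxJ}$, the function
$(\partial_x\Psi)\Psi^{-1}$ is entire in $z$. At infinity it equals
$\ri zJ+\ri[Y_1,J]+O(1/z)$. Liouville's theorem gives
$\partial_x\Psi=(\ri zJ+Q)\Psi$, and~\eqref{eq:Yk} gives the entries
of~$Q$. This proves~(3).

Let $\nu$ be even. The reflection $\la\mapsto-\la$ commutes with $B$ and
interchanges $e_1$ and $e_2$, so $r$ is real. The vector
$\mathbf f=\Psi\,(1,1)^{\mathsf T}$ solves
$\mathbf f'=(\ri zJ+Q)\mathbf f$. Hence $\tilde u:=(f_1-f_2)/(2\ri)$ and
$v:=(f_1+f_2)/2$ satisfy $\tilde u'=zv-r\tilde u$ and $v'=rv-z\tilde u$,
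which yields $-\tilde u''+(r^2-r')\tilde u=z^2\tilde u$. On the other
hand, \eqref{eq:GLM} says that
$k(x,y)=-2\int u(\mu,x)\sin\mu y\,d\nu(\mu)$. On odd functions $K$ acts
with the kernel $2\int_0^x\sin\la t\,\sin\mu t\,dt$, so that
$u+Ku=\sin\la x$. Thus $u=\tilde u$, and (4) follows from
Proposition~\ref{pro:GL}.
\end{proof}

By part~(3), $Y_k'=\ri[J,Y_{k+1}]+QY_k$ for $k\ge1$. Every term on the
right contains an off-diagonal entry of one of the matrices $Y_m$.
Combining this with part~(4), we get the following.

\begin{corollary}\label{cor:poly}
For even $\nu$, each derivative $q_\nu^{(j)}$, $j\ge0$, is a universal
polynomial in the entries of $Y_1,Y_2,\dots$, and every monomial of this
polynomial contains an off-diagonal entry.
\end{corollary}

\section{Asymptotics of the function $Y$}\label{sec:asym}

We begin with a rough estimate. Put
\[
    D:=\langle B^{-1}e_1,e_1\rangle=\langle B^{-1}e_2,e_2\rangle;
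\]
the two quantities agree because the kernel of $K$ is real.

\begin{lemma}\label{lem:D}
Assume that $\nu(\bR)\le1$, that $x\ge e^2$, and that every point of
$\supp\nu$ lies within $1/x$ of one of the real points
$\la_1,\dots,\la_m$. Then $D\le6m(\log x)^2/x$.
\end{lemma}

\begin{proof}
For $g\in L_2(-x,x)$ we have
$D=\langle e_1-Tg,f_1\rangle+\langle g,T^*f_1\rangle$, while
$\|f_1\|^2+\|T^*f_1\|^2=D$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:var}
    D\le\|g\|^2+\|e_1-Tg\|^2_{L_2(\nu)}.
\end{equation}
Put $y:=(\log x)/x$, $s:=\lceil\log x\rceil$ and
\[
    b(\la):=\prod_{j=1}^m\Bigl(\frac{\la-\la_j}{\la-\la_j-2\ri y}\Bigr)^s .
\]
On $\supp\nu$ we have $|b|\le(2xy)^{-s}\le1/x$. The poles of $b$ lie on
the line $\operatorname{Im}\la=2y$, so below this line
\[
    1-b(\la)=\int_0^\infty\phi(t)e^{-\ri\la t}\,dt,
\]
where $\phi$ is an exponential polynomial with $\phi(0)=2msy$. Since
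$|b|=1$ on the line $\operatorname{Im}\la=y$, Plancherel's theorem and
Fourier inversion give
\[
    \int_0^\infty|\phi(t)|^2e^{2yt}\,dt
    =\frac1\pi\int_\bR\operatorname{Re}\bigl(1-b(t+\ri y)\bigr)\,dt=2msy .
\]
In particular,
$\int_{2x}^\infty|\phi|\le\sqrt{ms}\,e^{-2xy}=\sqrt{ms}\,x^{-2}$. For
$g(t):=\phi(x-t)$ we find that
\[
    (e_1-Tg)(\la)=e^{\ri\la x}\Bigl(b(\la)
        +\int_{2x}^\infty\phi(t)e^{-\ri\la t}\,dt\Bigr).
\]
Now \eqref{eq:var} yields $D\le2msy+2x^{-2}+2msx^{-4}$, and the claim
follows.
\end{proof}

The number $D$ controls all the coefficients of $Y_\nu$. The proof uses a
standard estimate of the departure from normality; cf.~\cite{He}.

\begin{lemma}\label{lem:mom}
If $\supp\nu\subset[-\ell,\ell]$, then
$|(Y_k)_{jj'}|\le D(\ell+2D)^{k-1}$ for all $k\ge1$.
\end{lemma}

\begin{proof}
We have $B^{-1}=I-T(I+T^*T)^{-1}T^*$, and $T^*T$ has the kernel
$\int e^{\ri\la(t'-t)}d\nu(\la)$. Hence $D$ and the numbers~\eqref{eq:Yk}
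are continuous under weak convergence of measures on $[-\ell,\ell]$, and
we may assume that $\nu$ has finite support.

Put $S:=B^{-1/2}\Lambda B^{1/2}$ and $v_j:=B^{-1/2}e_j$, so that
$\|v_j\|^2=D$. The commutator $\Lambda B-B\Lambda$ has the kernel
$2\sin[(\la-\mu)x]$, whence
\[
    S-S^*=B^{-1/2}(\Lambda B-B\Lambda)B^{-1/2}
    =-\ri\bigl(\langle\cdot,v_1\rangle v_1-\langle\cdot,v_2\rangle v_2\bigr).
\]
The Hilbert--Schmidt norm of this operator is at most $2D$. Write $S$ as
an upper triangular matrix in an orthonormal basis. Its diagonal entries
lie in $\supp\nu$, and its entries above the diagonal are those of
$S-S^*$. Therefore $\|S\|\le\ell+2D$. It remains to note that
$\langle B^{-1}e_j,\Lambda^{k-1}e_{j'}\rangle
=\langle v_j,S^{k-1}v_{j'}\rangle$.
\end{proof}

Next we show that well separated parts of a measure contribute almost
additively. Gluing local solutions in this way is familiar from
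Riemann--Hilbert analysis~\cite{DZ}. What we need in addition is that the
off-diagonal error is proportional to the off-diagonal data. For a matrix
function $G$ on a circle $\Ga$, we denote by $\|G\|_\Ga$ its Wiener norm
and by $[G]_\Ga$ that of its off-diagonal part; see
Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:sum}
Let $A\subset\bR$ consist of $N$ points at mutual distances at least
$3\rho$, and let $\Ga_a$ be the circle $|z-a|=\rho$. Let
$\nu=\sum_{a\in A}\nu^a$, where $\nu^a\ge0$ is supported in
$[a-\rho/2,a+\rho/2]$, and put $G^a:=Y_{\nu^a}-I$. Assume that
\[
    \|G^a\|_{\Ga_a}\le\theta,\qquad[G^a]_{\Ga_a}\le\eps,\qquad4N\theta\le1.
\]
Then $Y_\nu=I+\sum_{a\in A}Z^a$, where $Z^a$ is a series in negative
powers of $z-a$ and
\[
    \|Z^a\|_{\Ga_a}\le2\theta,\qquad[Z^a-G^a]_{\Ga_a}\le4N\theta\eps .
\]
\end{lemma}

\begin{proof}
Let $\Pi_a^-$ and $\Pi_a^+$ select the negative and the non-negative
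powers in a Laurent series on $\Ga_a$. Put $Z^a:=\Pi_a^-Y_\nu$; then
$Y_\nu=I+\sum_aZ^a$ by Liouville's theorem. By Lemma~\ref{lem:Y}(1),
$Y_\nu=(I+R^a)(I+G^a)$ with $R^a$ analytic on and inside $\Ga_a$. Applying
$\Pi_a^-$ and $\Pi_a^+$ to this equality, we get
\begin{align}
    Z^a&=\Pi_a^-\bigl((I+R^a)G^a\bigr)=G^a+\Pi_a^-(R^aG^a),\label{eq:Z}\\
    R^a&=\sum_{a'\ne a}Z^{a'}-\Pi_a^+\bigl((I+R^a)G^a\bigr).\label{eq:R}
\end{align}
Put $\beta:=\max_a\|R^a\|_{\Ga_a}$ and $\eta:=\max_a[R^a]_{\Ga_a}$; both
are finite. By~\eqref{eq:move}, the norms of the entries of $Z^{a'}$ on
$\Ga_a$ do not exceed their norms on $\Ga_{a'}$. Hence \eqref{eq:Z},
\eqref{eq:R} and~\eqref{eq:alg} imply that
\[
    \beta\le N(1+\beta)\theta,\qquad
    \eta\le N\bigl((1+\beta)\eps+\eta\theta\bigr).
\]
As $N\theta\le\frac14$, it follows that
$\beta\le\frac43N\theta\le\frac13$ and $\eta\le2N\eps$. Returning
to~\eqref{eq:Z}, we obtain $\|Z^a\|_{\Ga_a}\le(1+\beta)\theta$ and
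$[Z^a-G^a]_{\Ga_a}\le\beta\eps+\eta\theta\le4N\theta\eps$.
\end{proof}

We now turn to the sets $A_l$ from the Introduction. The set $A_l$ is
symmetric and lies in $[-\rho_{l-1}/4,\rho_{l-1}/4]$, and its $N_l$ points
are at mutual distances at least $4\rho_l$. Let $\mu_l$ be the uniform
probability measure on $A_l$, and put
\[
    \nu_l:=\mu_{l+1}*\mu_{l+2}*\cdots,\qquad l\ge0 .
\]
This is an even probability measure on $[-\rho_l/2,\rho_l/2]$, and
\begin{equation}\label{eq:split}
    \nu_{l-1}=\frac1{N_l}\sum_{a\in A_l}\nu_l(\cdot-a).
\end{equation}
Taking the norms on the circle $|z|=\rho_l$, we set
\[
    \theta_l(x):=\sup_{0\le t\le1}\|Y_{t\nu_l}-I\|,\qquad
    \eps_l(x):=\sup_{0\le t\le1}[Y_{t\nu_l}].
\]

\begin{lemma}\label{lem:step}
If $l\ge1$ and $8N_l^2\theta_l(x)\le1$, then
\[
    \theta_{l-1}(x)\le\theta_l(x),\qquad
    \rho_{l-1}\eps_{l-1}(x)\le4P_l(x)\,\rho_l\eps_l(x).
\]
\end{lemma}

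\begin{proof}
We drop the index $l$, write $\rho':=\rho_{l-1}$, and denote by $\Ga'$ the
circle $|z|=\rho'$. In view of Lemma~\ref{lem:Y}(2), we can apply
Lemma~\ref{lem:sum} to the decomposition~\eqref{eq:split} of
$t\nu_{l-1}$. Each $a\in A$ is at distance at least $\rho'/2$ from $\Ga'$.
By~\eqref{eq:move}, passing from $\Ga_a$ to $\Ga'$ therefore multiplies
the norm of a series in negative powers of $z-a$ by at most $2/M$. Since
$M\ge16N$, we get
\begin{gather*}
    \theta_{l-1}\le N\cdot2\theta\cdot\frac2M\le\theta,\\
    \Bigl[\sum_a(Z^a-G^a)\Bigr]_{\Ga'}
    \le N\cdot4N\theta\eps\cdot\frac2M\le\frac\eps M .
\end{gather*}

It remains to estimate the linear term $\sum_aG^a$. By
Lemma~\ref{lem:Y}(2), each of its off-diagonal entries has the form
\[
    \sum_{k\ge1}g_k\sum_{a\in A}e^{\pm2\ri ax}\Bigl(\frac\rho{z-a}\Bigr)^k,
    \qquad\sum_{k\ge1}|g_k|\le\eps .
\]
The terms with $k\ge2$ have total norm at most $N\eps(2/M)^2\le\eps/M$ on
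$\Ga'$. The norm of the term with $k=1$ equals
\[
    \frac{|g_1|}M\sum_{j\ge0}
    \Bigl|\sum_{a\in A}e^{\pm2\ri ax}(a/\rho')^j\Bigr| .
\]
The inner sum is bounded by $P(x)$ for $j=0$. For $j\ge1$ it is bounded by
$3\cdot4^{-j}P(x)$, by summation by parts and the inequality
$|a/\rho'|\le\frac14$. So this term has norm at most $2P\eps/M$.
Altogether $\eps_{l-1}\le(2P+2)\eps/M\le4P\eps/M$, as required.
\end{proof}

\begin{proposition}\label{pro:asym}
For each fixed $l\ge0$ we have $\theta_l(x)\to0$ and
$\eps_l(x)=o(w(x))$ as $x\to\infty$.
\end{proposition}

\begin{proof}
Let $x\in I_n$ with $n$ large, and put $L:=L(n)$. Note that
$\log x\le Cn^2$ and $\rho_n<1/x\le\rho_{n-1}$. The support of $\nu_L$
lies within $\rho_n$ of the set $A_{L+1}+\dots+A_n$. By Lemma~\ref{lem:D},
the number $D$ for any of the measures $t\nu_L$, $0\le t\le1$, satisfies
\[
    D\le Cn^4N_{L+1}\cdots N_n\,\rho_{n-1}.
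\]
We draw two conclusions. First, $n-L=O(n^{1/4})$ and $M_n\le e^{Cn}$, so
that $D\le e^{Cn^{5/4}}\rho_n$. Second, $N_j/M_j\le2^{-j^{3/4}}$ and
$\sum_{j=L+1}^{n-1}j^{3/4}\ge4n$ for large $n$, so that
\[
    \frac D{\rho_L}\le Cn^4N_n\prod_{j=L+1}^{n-1}\frac{N_j}{M_j}
    \le Cn^42^{-3n}.
\]
By Lemma~\ref{lem:mom}, each entry of $Y_{t\nu_L}-I$ has norm at most
$D/(\rho_L/2-2D)\le4D/\rho_L$ on the circle $|z|=\rho_L$. Thus
\[
    \theta_L(x)\le Cn^42^{-3n},\qquad
    \rho_L\eps_L(x)\le e^{Cn^{5/4}}\rho_n .
\]
For large $n$ we have $8N_j^2\theta_L(x)\le1$ for all $j\le L$. Hence
Lemma~\ref{lem:step} applies successively at the levels
$L,L-1,\dots,l+1$. It gives $\theta_l(x)\le\theta_L(x)$ and, since
$P_j\ge1$,
\[
    \rho_l\eps_l(x)\le4^ne^{Cn^{5/4}}\rho_n\prod_{j=1}^LP_j(x)
    =4^ne^{Cn^{5/4}-n^{3/2}}w(x).\qedhere
\]
\end{proof}

\section{The inverse problem}\label{sec:inverse}

The definition of the $\rho_l$ shows that
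\begin{equation}\label{eq:count}
    N_1\cdots N_n\le e^{-cn^{7/4}}\rho_n^{-d},\qquad
    N_1\cdots N_n=\rho_n^{-d+o(1)}\quad(n\to\infty).
\end{equation}
As $1\le P_l\le N_l$, the function $w$ is bounded, and it is bounded away
from zero on compact sets.

\begin{lemma}\label{lem:dim}
Each $\nu_l$ is continuous and has exact dimension $d$, and its support
has Lebesgue measure zero.
\end{lemma}

\begin{proof}
For $n>l$ the support is covered by $N_{l+1}\cdots N_n$ intervals of
length $\rho_n$ and of equal mass, which are at least $2\rho_n$ apart.
By~\eqref{eq:count}, it has measure zero and dimension at most $d$. An
interval of length $t\in[\rho_n,\rho_{n-1})$ meets at most one interval of
generation $n-1$. Its mass is therefore at most
$(N_{l+1}\cdots N_{n-1})^{-1}\le t^{d-o(1)}$ as $t\to0$. Hence $\nu_l$
vanishes on sets of dimension less than $d$.
\end{proof}

Call a measure \emph{admissible} if it is even and has the form
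\begin{equation}\label{eq:adm}
    \nu=\sum_{a\in A}t_a\,\nu_l(\cdot-a),\qquad0\le t_a\le1,
\end{equation}
where $A\subset\bR$ is a finite set of points at mutual distances at least
$3\rho_l$. By~\eqref{eq:split}, the same measure has such a representation
with $l+1$ and $A+A_{l+1}$ in place of $l$ and $A$. It thus has one at
every deeper level.

\begin{lemma}\label{lem:adm}
Fix $l$, $A$ and $j\ge0$. Then $q_\nu^{(j)}(x)=o(w(x))$ as $x\to\infty$,
uniformly over all admissible measures~\eqref{eq:adm}.
\end{lemma}

\begin{proof}
By Proposition~\ref{pro:asym}, for large $x$ Lemma~\ref{lem:sum} applies
with $\theta=\theta_l(x)$ and $\eps=\eps_l(x)$. It gives
$\|Z^a\|_{\Ga_a}\le2\theta$ and $[Z^a]_{\Ga_a}\le2\eps$. We pass to a
fixed large circle centred at the origin by means of~\eqref{eq:move}. It
follows that each coefficient $Y_k$ is bounded and that its off-diagonal
entries are $O(\eps_l(x))$, uniformly in the $t_a$. Now apply
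Corollary~\ref{cor:poly} and Proposition~\ref{pro:asym}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:major}]
Let $U_1,U_2,\dots$ be all the open intervals with positive rational
endpoints. We construct admissible measures $\nu^{(m)}$, with potentials
$q_m$, starting from $\nu^{(0)}=0$ and $q_0=0$.

Suppose that $\nu^{(m-1)}$ has been chosen. Its support is compact and has
measure zero, so there is a point $b\in U_m$ outside it. Take $l$ so large
that $[b-\rho_l,b+\rho_l]\subset U_m$ and that the measures
\[
    \nu^{(m-1)}+t\bigl(\nu_l(\cdot-b)+\nu_l(\cdot+b)\bigr),
    \qquad0\le t\le1,
\]
are of the form~\eqref{eq:adm} with one and the same set $A$. By
Lemma~\ref{lem:adm} there is an $X$, independent of $t$, such that their
potentials and the first $m$ derivatives are bounded by $2^{-m-1}w$ on
$[X,\infty)$. On $[0,X]$ these potentials converge to $q_{m-1}$ with all
derivatives as $t\to0$. We can therefore fix $t>0$ so small that the
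resulting measure $\nu^{(m)}$ satisfies
\begin{gather}
    |q_m^{(j)}-q_{m-1}^{(j)}|\le2^{-m}w\quad\text{on }[0,\infty),
        \qquad0\le j\le m,\label{eq:diff}\\
    \int(1+|\la|)^m\,d\bigl(\nu^{(m)}-\nu^{(m-1)}\bigr)(\la)\le2^{-m}.
        \label{eq:mass}
\end{gather}

By~\eqref{eq:mass}, the $\nu^{(m)}$ increase to an even measure $\nu$ with
all moments finite, and the kernels $F$ converge locally uniformly with
all derivatives. Hence $q_m\to q:=q_\nu$ in the same sense. Summing
\eqref{eq:diff} over $m>j$ gives $|q^{(j)}-q_j^{(j)}|\le w$. Since
$q_j^{(j)}=O(w)$ by Lemma~\ref{lem:adm}, we get $|q^{(j)}|\le C_jw$.

In particular, $q$ is bounded. By Proposition~\ref{pro:GL},
$\tau=\tau_0+\tau_{\mathrm s}$, where $\tau_{\mathrm s}$ is the image of
$2\la^2d\nu$ under $\la\mapsto\la^2$. This map is bi-Lipschitz on the
closure of each interval $\pm U_m$. By Lemma~\ref{lem:dim},
$\tau_{\mathrm s}$ is a countable sum of singular continuous measures of
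exact dimension $d$, and so it is such a measure itself. Finally,
$\nu(U_m)>0$ for every $m$, whence $\supp\tau_{\mathrm s}=[0,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Put $d:=2(1-\al)$ and choose the $\xi_{l,j}$ by Lemma~\ref{lem:random}.
Since $L(n)\le n-2$, formulae \eqref{eq:w} and~\eqref{eq:count} give, for
$x\in I_n$,
\[
    w(x)\le e^{n^{3/2}}(Cn)^n\rho_n(N_1\cdots N_n)^{1/2}
    \le Ce^{-cn^{7/4}}\rho_n^{1-d/2}.
\]
Here $1-d/2=\al$, $\rho_n<1/x$ and $\log x\le Cn^2$. The potential of
Theorem~\ref{thm:major} thus has all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Take all $\xi_{l,j}=0$. Fix $p\in(1,\infty)$ and put $\ga:=(1-d)/p'$. For
large $n$ we apply Lemma~\ref{lem:AP} with $l=L(n)$ to the interval
$[0,\rho_n^{-1}]$; this is allowed because
$\pi/h_l\le\rho_l^{-1}\le\rho_n^{-1}$. Using~\eqref{eq:count}, we get
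\begin{align*}
    \int_{I_n}(1+x)^{\ga p}w(x)^p\,dx
    &\le C_p^n\,e^{pn^{3/2}}\rho_n^{p-1-\ga p}(N_1\cdots N_n)^{p-1}\\
    &\le C_p^n\,e^{pn^{3/2}-c(p-1)n^{7/4}},
\end{align*}
because $\ga p=(p-1)(1-d)$. The last expression is summable in $n$, so
$(1+x)^\ga w\in L_p(0,\infty)$. It remains to apply
Theorem~\ref{thm:major}, whose potential does not depend on $p$.
\end{proof}

\appendix

\section{Wiener algebras and exponential sums}\label{sec:app}

Let $\Ga$ be the circle $|z-a|=\rho$. The functions
$g(z)=\sum_{k\in\mathbb Z}g_k\rho^{-k}(z-a)^k$ with
$\|g\|_\Ga:=\sum|g_k|<\infty$ form a Banach algebra. Keeping only the
negative or only the non-negative powers does not increase the norm. For a
$2\times2$ matrix $G$ of such functions we put
\begin{align*}
    [G]_\Ga&:=\max\{\|G_{12}\|_\Ga,\|G_{21}\|_\Ga\},\\
    \|G\|_\Ga&:=\max\{\|G_{11}\|_\Ga,\|G_{22}\|_\Ga\}+[G]_\Ga .
\end{align*}
Then $\|I\|_\Ga=1$, and matrix multiplication gives
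\begin{equation}\label{eq:alg}
    \|GG'\|_\Ga\le\|G\|_\Ga\|G'\|_\Ga,\qquad
    [GG']_\Ga\le\|G\|_\Ga[G']_\Ga+[G]_\Ga\|G'\|_\Ga .
\end{equation}
Let $\Ga'$ be a circle at distance $\delta\ge\rho$ from $a$. Summing a
geometric series, we find that $\|(z-a)^{-1}\|_{\Ga'}=1/\delta$. Hence, if
$m\ge1$ and $g$ contains only the powers $(z-a)^{-k}$ with $k\ge m$, then
\begin{equation}\label{eq:move}
    \|g\|_{\Ga'}\le(\rho/\delta)^m\|g\|_\Ga .
\end{equation}

\begin{lemma}\label{lem:random}
The $\xi_{l,j}$ can be chosen so that $P_l(x)\le Cn\sqrt{N_l}$ whenever
$l\ge1$, $n\ge l+2$ and $x\in I_n$.
\end{lemma}

\begin{proof}
Fix $l$, and let the $\xi_{l,j}$ be independent and uniformly distributed
on $[-\frac14,\frac14]$. For $m\le N_l/2$ put
\[
    S_m(x):=\sum_{j\le m}\exp\bigl(2\ri x(j-\tfrac12+\xi_{l,j})h_l\bigr).
\]
Then $P_l\le4\max_m|S_m|$ and $|S_m'|\le N_l$. Let $n\ge l+2$ and
$x\in I_n$. Each term has expectation of modulus at most $2/(xh_l)$, and
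$xh_l\ge\rho_l/\rho_{l+1}\ge N_l$. So $|\mathbb ES_m(x)|\le1$. Hoeffding's
inequality, applied to the real and imaginary parts, gives
\[
    \mathbb P\bigl(|S_m(x)|>1+\kappa n\sqrt{N_l}\bigr)\le4e^{-\kappa^2n^2/4}.
\]
We use this for all $m$ and all points $x$ of a $1/N_l$-net in $I_n$.
There are at most $e^{Cn^2}$ such pairs, with $C$ independent of $l$. For
a large constant $\kappa$, also independent of $l$, the sum of the
probabilities over all pairs and all $n\ge l+2$ is less than $1$. Hence
some choice of the $\xi_{l,j}$ avoids all these events, and the bound on
$S_m'$ extends the estimate from the nets to the intervals $I_n$.
\end{proof}

\begin{lemma}\label{lem:AP}
Let all $\xi_{l,j}=0$ and $1<p<\infty$. Then, for every interval $\Delta$
of length at least $\pi/h_l$,
\[
    \int_\Delta(P_1\cdots P_l)^p\,dx\le C_p^l\,|\Delta|\,(N_1\cdots N_l)^{p-1}.
\]
\end{lemma}

\begin{proof}
Now $A_l$ is an arithmetic progression with step $h_l$, so that
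$P_l(x)\le g_l(x):=\min\{N_l,|\sin h_lx|^{-1}\}$. We prove the estimate
for the $g_l$ by induction. The function $g_l$ has period $\pi/h_l$, and
therefore
\begin{equation}\label{eq:mean}
    \int_\Delta g_l^p\,dx\le C_p'|\Delta|N_l^{p-1}.
\end{equation}
This settles the case $l=1$. For $l\ge2$, divide $\Delta$ into intervals
$\Delta'$ with lengths between $\pi/h_{l-1}$ and $2\pi/h_{l-1}$. On each
of them the function $1/g_l\ge1/N_l$ varies by at most
$2\pi h_l/h_{l-1}\le1/N_l$, so $\max_{\Delta'}g_l\le2\min_{\Delta'}g_l$.
By the induction hypothesis,
\[
    \int_{\Delta'}(g_1\cdots g_l)^p\,dx
    \le2^pC_p^{l-1}(N_1\cdots N_{l-1})^{p-1}\int_{\Delta'}g_l^p\,dx .
\]
Summing over $\Delta'$ and using~\eqref{eq:mean}, we obtain the claim with
$C_p:=2^pC_p'$.
\end{proof}

\end{document}
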